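\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{thm}

\newcommand{\A}{{\mathbb A}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\map}{\dashrightarrow}
\newcommand{\qtq}[1]{\quad\mbox{#1}\quad}
\newcommand{\tr}{\operatorname{Tr}}

\begin{document}

\title[Unirationality from one point]{Unirationality of complete intersections with a rational point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

Koll\'ar \cite{kol02}, completing work that began with \cite{segre},
proved that a smooth cubic hypersurface of dimension at least 2 is
unirational over its ground field as soon as it has one rational point.
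In higher degree, hypersurfaces and complete intersections of large
dimension are unirational over $\mathbb C$; see
\cite{morin, predonzan, cheng} for general ones and
\cite{hmp, br, er} for arbitrary smooth ones. These constructions start
from a large linear space on the variety. They apply over a nonclosed
field when its arithmetic supplies such a space, as in \cite{brandes}.
The density theorems for rational points in \cite{bds, ls} likewise
assume that diagonal forms in many variables have zeros. Over a general
field, even a quartic in very many variables can have a point but no
line. The lack of a method that avoids linear spaces is pointed out in
\cite[1.2]{hmp}; special quartics and quintics are treated in
\cite{zak, massarenti}.

We show that, in large dimension, one point is enough in every degree.

\begin{thm}\label{main.thm}
For all $d,c\geq 1$ there is a number $N(d,c)$ with the following
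property. Let $k$ be any field of characteristic $0$ or greater than
$d$. Let $X\subset \p^N$ be a smooth complete intersection of $c$
hypersurfaces of degrees $\leq d$ over $k$, where $N\geq N(d,c)$.
Then these conditions are equivalent:
\begin{enumerate}
\item $X(k)\neq\emptyset$.
\item There is a dominant $k$-map from an affine space to $X$.
\item There is a separable, dominant $k$-map from an affine space to $X$.
\end{enumerate}
\end{thm}

Here the maps are rational maps, and the bound does not depend on $k$.
The theorem comes from a more precise result, which allows singular
varieties. Say that forms $f_1,\dots,f_c$ over $k$ have {\it strength}
$>\rho$ if no nontrivial $k$-linear combination of those of a given
degree is a sum of at most $\rho$ products of two $k$-forms of positive
degree. The empty sum is included.

\begin{thm}\label{jet.thm}
For all $d,c,n\geq 1$ there is a number $\rho=\rho(d,c,n)$ with the
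following property. Let $k$ be an infinite field of characteristic $0$
or greater than $d$. Let $P_1,\dots,P_c\in k[y_1,\dots,y_N]$ be
nonconstant polynomials of degrees $\leq d$ whose leading forms have
strength $>\rho$. Suppose that $y^0\in k[t]^N$ satisfies
$P_i(y^0)\equiv 0 \bmod t^n$ for all $i$, and that the Jacobian matrix
of the $P_i$ has rank $c$ at $y^0(0)$.

Then there is a $y\in k(t)^N$ such that $P_i(y)=0$ for all $i$ and
$y\equiv y^0 \bmod t^n$.
\end{thm}

\begin{exmp}
Let $d\geq 2$ and $k={\mathbb C}(a_2,\dots,a_N)$, and consider
$$
X=(x_0^d-x_1^d+a_2x_2^d+\cdots+a_Nx_N^d=0)\subset \p^N.
$$
The section $x_0=0$ has no $k$-points. Indeed, if the $x_i$ are
polynomials in the $a_j$, then the leading monomials of the nonzero
summands have distinct exponents modulo $d$. So $X$ contains no
$k$-line. It does contain $(1:1:0:\cdots:0)$, hence it is unirational
over $k$ for large $N$.
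\end{exmp}

Since (\ref{main.thm}) is uniform in $k$, it applies to all twisted
forms of a variety at once.

\begin{cor}
Let $X$ be as in (\ref{main.thm}) and let $G\subset GL_{N+1}$ be a
smooth algebraic $k$-subgroup which preserves $X$ and fixes a point of
$X(k)$. Then $X$ is the target of a dominant $G$-equivariant rational
map from a linear representation of $G$.
\end{cor}

Proof. By \cite[Theorem 1.1(c)]{dr}, such a map exists iff the twist of
$X$ by every $G$-torsor over every infinite field $F\supset k$ is
unirational over $F$. By Hilbert 90 the twist lies in $\p^N_F$. It is
a smooth complete intersection of the same multidegree, and the fixed
point gives an $F$-point on it.\qed

\begin{ques}
For a smooth projective, geometrically unirational variety over an
infinite field, \cite{kol02} asks how unirationality, density of
rational points and existence of a rational point are related. By
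(\ref{main.thm}) the three are equivalent for the varieties considered
there. The general problem remains open, and our proof leaves two
further ones. Does (\ref{main.thm}) hold in characteristic $p\leq d$?
How large must $N(d,c)$ be? The argument below gives no explicit value.
\end{ques}

\begin{say}[Proof of (\ref{jet.thm}) $\Rightarrow$ (\ref{main.thm})]{\ }

The implication (3) $\Rightarrow$ (2) is trivial. A proper variety which
receives a rational $k$-map from an affine space has a $k$-point
\cite{nishimura}, so (2) $\Rightarrow$ (1).

Assume (1). Put $\rho=\rho(d,c,2)$ and $N(d,c)=c+2\rho+2$, and let
$m=N-c$. Choose coordinates so that the given point is the origin of
the chart $x_0\neq 0$ and its tangent space is $y_{m+1}=\cdots=y_N=0$.
We work over the infinite field $k'=k(a_1,\dots,a_m)$.

The equations of $X$, restricted to $x_0=0$, have strength $>\rho$.
Otherwise, let $f$ be a nontrivial combination of the equations whose
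restriction violates this. If $f$ is linear then it is a nonzero
multiple of $x_0$, which does not vanish at our point. If not, $f$ is a
sum of at most $\rho+1$ products. The factors have a common zero on
$X$ since $\dim X\geq 2\rho+2$. There $df=0$, contrary to smoothness.

So (\ref{jet.thm}) applies to the affine equations of $X$ and to
$y^0=t(a_1,\dots,a_m,0,\dots,0)$. The resulting $y$ is a $k$-map
$\A^{m+1}\map X$ in the variables $a_1,\dots,a_m,t$, and
$$
\det(\partial y_i/\partial a_j)_{1\leq i,j\leq m}\equiv t^m \bmod t^{m+1}.
$$
Thus the map is dominant and separable.\qed
\end{say}

The rest of the paper proves (\ref{jet.thm}). We describe the idea
first, then carry it out in three stages. Four lemmas on forms of high
strength, (\ref{restr.lem})--(\ref{curve.lem}), are proved at the end
and do not depend on these stages.

\begin{say}[The idea of the construction]{\ }

Let $f$ be a form of degree $\delta$ with $f(v)=0$. If the line $v+ub$
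meets $(f=0)$ to order $\delta-1$ at $u=0$, then its last intersection
point is rational. The conditions on $b$ have degrees
$1,\dots,\delta-2$. This is the classical method of highly tangent
lines, made into a general induction in \cite{cheng}. Over a nonclosed
field it breaks down, since the quadratic condition can be anisotropic.

We replace the line by a curve of large degree $e$,
$$
Y(u)=z(u)+u^eb \qtq{where} z(u)=v+z_1u+\cdots+z_{e-1}u^{e-1},
$$
and ask for contact of order $\delta e-1$ at $u=0$. Again a single
intersection point remains. The first $e$ conditions say that $z$ is a
jet on $(f=0)$. If $v$ is a smooth point, these jets form an affine
space. The other conditions have degrees $<\delta$ in $b$.

There is still no visible solution over $k$. There are solutions over
$k((t))$, obtained by smoothing a union of conjugate rational curves as
in \cite{kol99}. We therefore run the induction on systems over $k(t)$
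with a $k((t))$-point, and show that they acquire rational solutions
after a substitution $t\mapsto\tau(t)$.
\end{say}

\begin{say}[Infinitely many variables]\label{ultra}{\ }

To avoid tracking constants we use ultraproducts, as in \cite{ess}.
Fix $d$. For $\nu=1,2,\dots$ let $k_\nu$ be an infinite field in which
$d!\neq 0$, and let $V_\nu$ be a finite dimensional $k_\nu$-vector
space with $\dim V_\nu\to\infty$. Fix a nonprincipal ultrafilter. Let
$K$, $V$ and $R_j$ be the ultraproducts of the $k_\nu$, of the $V_\nu$,
and of the spaces of degree $j$ forms on $V_\nu$. Set
$$
R=\bigoplus_{j\geq 0}R_j,\qquad R_+=\bigoplus_{j>0}R_j,\qquad
Q=R_+/R_+^2=\bigoplus_{j>0}Q_j .
$$
Then $K$ is an infinite field in which $d!\neq 0$, and $R$ is a graded
domain of functions on $V$. These functions are polynomial on every
finite dimensional subspace, and $R$ is closed under the directional
derivatives $\partial_w$, $w\in V$. Homogeneous lifts of a homogeneous
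basis of $Q$ generate the $K$-algebra $R$. Each power $V^a$ is an
ultraproduct of the same kind, so everything proved for $V$ applies
to it.

Countably many nonzero elements $\Delta_1,\Delta_2,\ldots$ of $R$ are
simultaneously nonzero at some point of $V$. To see this, choose the
$\nu$th component of the point outside the zero sets of those among
the $\nu$th components of $\Delta_1,\dots,\Delta_\nu$ that are nonzero.

For a $K$-algebra $A$ write $V_A=V\otimes_KA$, and similarly $R_A$ and
$Q_A$. Every element of $V_A$ lies in $W_A$ for some finite dimensional
$W\subset V$. Put $\OO=K[[t]]$ and $\Omega=K((t))$. Elements of
$V_{\OO}$ are called {\it integral}. Congruences and closeness in
$V_\Omega$ and $R_\Omega$ refer to the submodules $t^nV_{\OO}$ and
$t^nR_{\OO}$.
\end{say}

\begin{defn}
Let $F\supset K$ be a field. A finite system $P=(P_1,\dots,P_c)$ of
nonconstant elements of $R_F$ of degrees $\leq d$ is {\it strong} if
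its leading forms have linearly independent images in $Q_F$.

A solution $y$ of $P=0$ is {\it smooth} if the linear forms $dP_i(y)$
are linearly independent. They are then independent on some finite
dimensional subspace containing $y$. Hensel's lemma and the implicit
function theorem are always applied inside such a subspace.

A strong system over $K(t)$ has {\it type} $(\delta,r)$ if its degrees
are $\leq\delta$ and its leading forms of degree $\delta$ map into
$U\otimes_K K(t)$ for some $K$-subspace $U\subset Q_\delta$ of
dimension $\leq r$.

Finally, let $g=(g_1,\dots,g_m)$ be a strong system of forms in $R$ of
degrees $d_i$. A vector $v\in V$ is {\it admissible} for $g$ if the
forms $\partial_v^ag_i$, for $1\leq i\leq m$ and $0\leq a<d_i$, make up
a strong system. In particular, the $dg_i(v)$ are then linearly
independent.
\end{defn}

The statement proved by induction is the following. A superscript
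$\tau$ denotes the substitution of $\tau(t)$ for $t$.

\begin{prop}\label{main.prop}
Let $P$ be a strong system over $K(t)$ with a smooth solution
$\hat y\in V_\Omega$, and let $n\geq 1$. Then there are $\tau\in K(t)$
with a simple zero at $t=0$ and $y\in V_{K(t)}$ such that
$$
P^\tau(y)=0\qtq{and} y\equiv \hat y^\tau \bmod t^n.
$$
\end{prop}

\begin{say}[Proof of (\ref{main.prop}) $\Rightarrow$ (\ref{jet.thm})]{\ }

Suppose that for some $d,c,n$ there is a counterexample with $\rho=\nu$
for every $\nu$. After adding unused variables, the number of variables
tends to infinity. We may also assume that $\deg y^0<n$. The
ultraproduct is a strong system $P$ over $K$ together with a solution
$y^0\in V_{K[t]}$ modulo $t^n$, and $y^0(0)$ is a smooth solution.
By Hensel's lemma there is a smooth solution $\hat y\in V_{\OO}$ with
$\hat y\equiv y^0 \bmod t^n$.

Take $\tau$ and $y$ from (\ref{main.prop}). Here $P^\tau=P$. Choose
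$\pi\in tK[t]$ with $\tau(\pi(t))\equiv t \bmod t^{n+1}$. Then $y^\pi$
solves $P=0$ and is congruent to $y^0$ modulo $t^n$. Write
$y^\pi=A/B$ with $A\in V_{K[t]}$, $B\in K[t]$ and $B(0)=1$. The two
properties of $y^\pi$ amount to finitely many equations among the
coefficients of $A$ and $B$. So they hold in the $\nu$th component for
some $\nu$, a contradiction.\qed
\end{say}

We prove (\ref{main.prop}) by induction on the type, ordered
lexicographically. If $\delta=1$, the equations are linear, their
$K(t)$-solutions are dense among the $\Omega$-solutions, and $\tau=t$
works. For $\delta\geq2$, a system of type $(\delta,0)$ has type
$(\delta-1,r')$ for some $r'$. So from now on fix $\delta\geq 2$ and
$r\geq 1$, and assume (\ref{main.prop}) for type $(\delta,r-1)$. Let
$P$ have type $(\delta,r)$ but not $(\delta,r-1)$.

\begin{say}[First stage: moving to an admissible point]\label{first}{\ }

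We show that it is enough to prove the following.

\medskip
\noindent $(*)$ {\it Let $g=(g_1,\dots,g_m)$ be a strong system of
forms in $R$ of degrees $d_i\leq\delta$, exactly $r$ of which have
degree $\delta$. Let $v\in V$ be admissible and let $\gamma\in K[t]^m$
satisfy $\gamma(0)=g(v)$. Then $g(x)=\gamma(\tau)$ for some integral
$x\in V_{K(t)}$ and some $\tau\in K(t)$ with a simple zero at $t=0$.}
\medskip

Intersect the $\Omega$-span of the $dP_i(\hat y)$ with
$R_1\otimes\OO$. An $\OO$-basis of the intersection reduces modulo $t$
to linearly independent forms $\ell_1,\dots,\ell_c\in R_1$. Let
$B\in GL_c(\Omega)$ carry the $dP_i(\hat y)$ to this basis. We are free
to increase $n$. For large $n$, Taylor expansion gives
$$
t^{-n}B\cdot P(\hat y+t^nx)\equiv(\ell_1(x),\dots,\ell_c(x)) \bmod t.
$$
Let $V_0\subset V$ be the common kernel of the $\ell_i$. Choose
$y^1\in V_{K(t)}$ with $y^1\equiv\hat y \bmod t^{n+1}$, and put
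$$
P'(x)=P(y^1+t^nx).
$$
By Hensel's lemma, every $v\in V_0$ is the value at $t=0$ of a solution
$\hat x\in V_{\OO}$ of $P'=0$.

The leading forms of $P'$ are those of $P$ times powers of $t$. Thus
$P'$ is strong, with the same $r$-dimensional space $U\subset Q_\delta$
as $P$. Lift to $R$ a homogeneous basis of $Q$ that contains a basis of
$U$, and express the $P'_i$ in these generators. (This is the
regularization of \cite{schmidt, ah}.) We get
$P'_i\in K(t)[g_1,\dots,g_m]$ with $g$ as in $(*)$. By
(\ref{int.lem}.1), the subscheme
$$
Z=(P'=0)\subset \operatorname{Spec}K(t)[g_1,\dots,g_m]=\A^m_{K(t)}
$$
is an affine space over $K(t)$.

By (\ref{der.lem}) there is an admissible $v\in V_0$. Let $\hat x$ be a
corresponding solution. Since $Z(K(t))$ is dense in $Z(\Omega)$, we can
approximate $g(\hat x)$ by a point $\gamma\in Z(K(t))$ which is regular
at $t=0$ and has $\gamma(0)=g(v)$. Let $\kappa\in K[t]$ be a common
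denominator of the $\gamma_i$ with $\kappa(0)=1$. Apply $(*)$ to the
polynomials $\kappa^{d_i}\gamma_i$ and divide the resulting vector by
$\kappa(\tau)$. This gives an integral $x\in V_{K(t)}$ with
$g(x)=\gamma(\tau)$. Hence $(P')^\tau(x)=0$, and
$y=(y^1)^\tau+\tau^nx$ has the properties required in
(\ref{main.prop}).
\end{say}

It remains to prove $(*)$. We number the forms so that $d_1=\delta$.

\begin{say}[Second stage: a rational curve over $\Omega$]\label{second}{\ }

Choose $E\geq 1$ with $E\geq\deg\gamma_i$ for all $i$. Consider the
identities
\begin{equation}\label{tooth.eq}
g_i(v+\eta(s))=\gamma_i(s) \qtq{where} \eta(s)=\eta_1s+\cdots+\eta_Es^E.
\end{equation}
The constant terms agree. By (\ref{curve.lem}), the coefficients of
$s,\dots,s^{d_iE}$ form a strong system on $V^E$. By
(\ref{int.lem}.2) it has a smooth solution over a finite separable
extension $L/K$. We glue the conjugates of this curve at $s=0$ and
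deform the union. The computation uses the partial fractions familiar
from algebraic patching \cite{hv}.

Write $L=K(\theta)$ with $\theta\neq 0$. Let $\sigma_1,\dots,\sigma_q$
be the $K$-embeddings of $L$ into $\bar K$ and let
$\theta_j=\sigma_j(\theta)$. With a new variable $u$, set
$$
s_j=\frac{tu}{1-\theta_ju},\qquad D(u)=\prod_j(1-\theta_ju),\qquad
h(u)=\sum_j\frac{u}{1-\theta_ju}.
$$
Then $D\in K[u]$, and $h\in K(u)$ is nonzero since it has poles. For a
polynomial $p=\sum_{l\geq1}c_ls^l$ with $c_l\in L[[t]]$, define
$$
\tr p=\sum_{j,l}\sigma_j(c_l)s_j^l\in\Omega(u).
$$
For example, $\tr s=th(u)$. The map $\tr$ is $\OO$-linear, and it is
injective as one sees from the poles. Let $\Lambda_a$ be the image of
the polynomials of degree $\leq a$. It is a free $\OO$-module of rank
$aq$. Comparing dimensions, we get
\begin{equation}\label{span.eq}
\Lambda_a\otimes_{\OO}\Omega=
\{\phi/D^a : \phi\in\Omega[u],\ \deg\phi\leq aq,\ \phi(0)=0\}.
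\end{equation}
For $i\neq j$ we have
$$
s_is_j=t\,\frac{s_i-s_j}{\theta_i-\theta_j}.
$$
By repeated use of this, $s_i^as_j^b$ with $a,b\geq 1$ is $t$ times a
$\bar K[t]$-linear combination of $s_i,\dots,s_i^a,s_j,\dots,s_j^b$.
Together with Galois invariance, this shows that
\begin{equation}\label{mult.eq}
\tr p\cdot\tr p'-\tr(pp')\in t\Lambda_{a+b}
\qtq{if} \deg p\leq a,\ \deg p'\leq b.
\end{equation}

Now let the coefficients of $\eta$ vary in $V_{L[[t]]}$. By
(\ref{mult.eq}),
\begin{equation}\label{comb.eq}
g_i(v+\tr\eta)-\gamma_i(th(u))
\end{equation}
lies in $\Lambda_{d_iE}$, and modulo $t\Lambda_{d_iE}$ it equals
$\tr\bigl(g_i(v+\eta(s))-\gamma_i(s)\bigr)$. So the vanishing of
(\ref{comb.eq}) is a system of polynomial equations over $\OO$ whose
reduction modulo $t$ is the restriction of scalars of (\ref{tooth.eq})
from $L$ to $K$. By Hensel's lemma our smooth $L$-solution lifts to a
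smooth solution over $\OO$.

Put $e=qE$ and clear denominators by setting
$$
Y(u)=D^E\cdot(v+\tr\eta)=v+Y_1u+\cdots+Y_eu^e,\qquad
\Gamma_i(u)=D^{d_iE}\gamma_i(th(u)).
$$
Here $\Gamma_i\in K[t][u]$ has degree $\leq d_ie$ in $u$ and constant
term $g_i(v)$. By (\ref{span.eq}), passing from (\ref{comb.eq}) to the
identities $g_i(Y(u))=\Gamma_i(u)$ is an invertible affine change of
the unknowns and an invertible linear change of the equations over
$\Omega$. Hence these identities, viewed as a system on $V^e$, have a
smooth solution over $\Omega$, and this solution is integral.

Choose $\beta\in K$ with $D(\beta)\neq0$ and $h(\beta)\neq 0$. By the
implicit function theorem, for large $M$ the perturbed system
\begin{equation}\label{curve.eq}
\begin{aligned}
g_1(Y(u))&=\Gamma_1(u)+t^Mu^{\delta e-1}(u-\beta),\\
g_i(Y(u))&=\Gamma_i(u)\qquad (i>1)
\end{aligned}
\end{equation}
also has an integral solution $\hat Y$ which is smooth over $\Omega$.
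This system is defined over $K(t)$, and it is strong by
(\ref{curve.lem}).
\end{say}

\begin{say}[Third stage: the residual point]\label{third}{\ }

Write $Y(u)=z(u)+u^eb$ with $z(u)=v+z_1u+\cdots+z_{e-1}u^{e-1}$.
The coefficients of $u^l$ in (\ref{curve.eq}) for $1\leq l<e$ do not
involve $b$. They have the shape
\begin{equation}\label{jet.eq}
dg_i(v)(z_l)=(\mbox{a polynomial in $z_1,\dots,z_{l-1}$ over $K(t)$}).
\end{equation}
Call a solution $z$ of (\ref{jet.eq}) a {\it jet}. For a fixed jet, the
remaining coefficients of (\ref{curve.eq}) form a system $P_z$ in the
unknown $b$. Since
$$
g_i(z(u)+u^eb)=\sum_{j=0}^{d_i}\frac{u^{je}}{(d_i-j)!}\,
(\partial_{z(u)}^{\,d_i-j}g_i)(b),
$$
the coefficient of $u^{je+l}$ with $0\leq l<e$ has degree $\leq j$ in
$b$. For $1\leq j<d_i$, its part of degree $j$ is a nonzero constant
times
$$
f_{ijl}=\mbox{the coefficient of $u^l$ in }\partial_{z(u)}^{\,d_i-j}g_i.
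$$
For $j=d_i$ only $l=0$ occurs, and the part of degree $d_i$ is $g_i$.
Call a jet {\it good} if the $f_{ijl}$ and the $g_i$ together make up a
strong system. Then $P_z$ is strong.

\medskip
{\it Good jets over $K(t)$ are dense among the jets over $\Omega$.}
We choose $z_1,z_2,\dots$ in turn. The form $f_{ijl}$ depends only on
$z_1,\dots,z_l$. The $f_{ij0}$ and the $g_i$ are independent in $Q$
because $v$ is admissible. Suppose that $z_1,\dots,z_{l-1}$ have been
chosen very close to the coefficients of a given $\Omega$-jet. As the
$dg_i(v)$ are independent, (\ref{jet.eq}) has a solution
$z_l\in V_{K(t)}$ close to the next coefficient. Take a finite
dimensional $S\subset Q$ such that $S\otimes K(t)$ contains the images
of the $g_i$ and of all $f_{ijl'}$ with $l'\leq l$. Apply
(\ref{der.lem}) to the strong system $(\partial_v^ag_i)$. It gives a
$w\in V$, killed by every $dg_i(v)$, such that the forms
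$\partial_w\partial_v^ag_i$ with $0\leq a\leq d_i-2$ are independent in
$Q/S$. Replace $z_l$ by $z_l+t^\mu w$ with $\mu$ large. This preserves
(\ref{jet.eq}) up to level $l$ and adds
$$
t^\mu(d_i-j)\,\partial_w\partial_v^{\,d_i-j-1}g_i
$$
to $f_{ijl}$. The $g_i$ and the $f_{ijl'}$ with $l'\leq l$ are now
independent in $Q_{K(t)}$, and we can continue.

\medskip
{\it There is a good integral jet $z$ over $K(t)$ such that $P_z$ has a
smooth, integral solution $\hat b\in V_\Omega$.}
Fix any good jet $z^*$ over $K(t)$. Let $W\subset V$ be a sufficiently
large finite dimensional subspace; in particular, $W_\Omega$ contains
the coefficients of $z^*$ and of $\hat Y$. By (\ref{int.lem}.2), the
equations (\ref{curve.eq}) define a geometrically integral variety
${\mathcal M}\subset W_\Omega^e$, and $\hat Y$ is a smooth point of it.
Let ${\mathcal M}^0\subset{\mathcal M}$ be the open set of pairs
$(z,b)$ at which the differentials of $P_z$ with respect to $b$ are
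independent on $W$. By (\ref{int.lem}.2) applied to $P_{z^*}$, this
open set is not empty. Every $t$-adic neighborhood of a smooth
$\Omega$-point of ${\mathcal M}$ is Zariski dense. So after a small
change we may assume that $\hat Y\in{\mathcal M}^0(\Omega)$.

Now approximate the jet of $\hat Y$ by a good jet $z$ over $K(t)$. This
jet need not lie in $W$, but the coefficients of $P_z|_W$ depend
continuously on $z\in V_\Omega^{e-1}$. The implicit function theorem
therefore gives $\hat b\in W_\Omega$.

\medskip
We can now use the induction. The equations of $P_z$ of degree $\delta$
are the coefficients of $u^{\delta e}$ for those $i$ with $d_i=\delta$.
Their leading forms are the $g_i$, which are defined over $K$. Delete
the one with $i=1$. What remains is a strong system of type
$(\delta,r-1)$ with the smooth solution $\hat b$. Apply
(\ref{main.prop}) to it with $n=M+1$. We obtain $\tau_0\in K(t)$ with
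a simple zero at $t=0$, and a solution $b\in V_{K(t)}$ of the
substituted system with $b\equiv\hat b^{\tau_0} \bmod t^{M+1}$.

The curve $Y(u)=z^{\tau_0}(u)+u^eb$ is integral and defined over
$K(t)$. It satisfies all but one of the equations (\ref{curve.eq}),
with $\tau_0$ in place of $t$. Explicitly,
\begin{align*}
g_1(Y(u))&=\Gamma_1^{\tau_0}(u)+u^{\delta e-1}(\alpha u-\tau_0^M\beta),\\
g_i(Y(u))&=\Gamma_i^{\tau_0}(u)\qquad(i>1),
\end{align*}
where $\alpha\in K(t)$ and
$$
\alpha=\tau_0^M+g_1(b)-g_1(\hat b^{\tau_0})\equiv\tau_0^M \bmod t^{M+1}.
$$
The error term vanishes at $u_0=\tau_0^M\beta/\alpha\in K(t)$, and
$u_0(0)=\beta$. Set
$$
x=Y(u_0)/D(u_0)^E\qtq{and}\tau=\tau_0\cdot h(u_0).
$$
By the definition of the $\Gamma_i$, we have $g_i(x)=\gamma_i(\tau)$
for all $i$. The vector $x$ is integral since $D(\beta)\neq0$, and
$\tau$ has a simple zero at $t=0$ since $h(\beta)\neq 0$. This proves
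$(*)$, and with it (\ref{main.prop}).\qed
\end{say}

We turn to the lemmas, in the setting of (\ref{ultra}). The first three
are variants of known results: see \cite{bde, kz} for the universality
of forms of high strength and \cite{ah, ess} for the integrality of
their zero sets. We include proofs, since we need the statements over
an arbitrary, possibly imperfect, field $K$. The shift of the base
point in the first proof is an idea used in \cite{bde}.

\begin{lem}\label{restr.lem}
Let $g_1,\dots,g_m\in R$ be a strong system of forms of degrees $d_i$,
and let $a\geq1$. For $w=(w_1,\dots,w_a)\in V^a$ write
$$
g_i(x_1w_1+\cdots+x_aw_a)=\sum_{|I|=d_i}c_{iI}(w)x^I.
$$
Then the functions $c_{iI}$ are algebraically independent over $K$.
\end{lem}

Proof. It is enough to find a point of $V^a$ where the $dc_{iI}$ are
linearly independent. Suppose there is none. Take a nonzero minor of
the Jacobian of maximal size, and border it with one more function and
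an arbitrary tangent vector. Expanding the larger determinant gives an
identity
$$
\sum h_{iI}(w)\,dc_{iI}(w)=0\qquad(w\in V^a),
$$
where the $h_{iI}$ are polynomial functions on $V^a$ as in
(\ref{ultra}), not all zero. Let $j$ be the largest $d_i$ for which
some $h_{iI}\neq 0$. Fix a $w$ at which one of the $h_{iI}$ with
$d_i=j$ does not vanish.

For $\lambda\in K^a$ and $y\in V$ put
$\lambda y=(\lambda_1y,\dots,\lambda_ay)$. Evaluate the identity at the
point $w+\lambda y$ on the tangent vector $\lambda y$, and view the
result as a function of $y$. The factor $dc_{iI}(w+\lambda y)(\lambda y)$
lies in $R_+$ and has degree $\leq d_i$. Its part of degree $d_i$ is
$d_i\binom{d_i}{I}\lambda^Ig_i(y)$. Thus in $Q_j$ we get
$$
j\sum_{i:\,d_i=j}\Bigl(\sum_I\binom{j}{I}h_{iI}(w)\lambda^I\Bigr)g_i=0.
$$
Since $j!\neq0$ in $K$, this relation is nontrivial for suitable
$\lambda$, a contradiction.\qed

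\begin{lem}\label{der.lem}
Let $g_1,\dots,g_m\in R$ be a strong system of forms of degrees $d_i$.
Let $V_0\subset V$ be a subspace of finite codimension and $S\subset Q$
a subspace of finite dimension. Then there is an admissible $w\in V_0$
such that the $\partial_wg_i$ with $d_i\geq2$ are linearly independent
in $Q/S$.
\end{lem}

Proof. We first show that for every $a$ there are $w_1,\dots,w_a\in V$
such that the forms
\begin{equation}\label{der.eq}
\partial_{w_1}^{I_1}\cdots\partial_{w_a}^{I_a}g_i
\qquad(1\leq i\leq m,\ |I|<d_i)
\end{equation}
make up a strong system.

Fix $\rho$. The forms of degree $j$ in $b$ variables depend on about
$b^j/j!$ parameters, and the sums of $\rho$ products on $O(b^{j-1})$
parameters. So for large $b$ there is a nonzero polynomial over $K$, on
the space of lists of forms in $b$ variables with the same degrees as
(\ref{der.eq}), whose nonvanishing implies strength $>\rho$. Evaluate
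(\ref{der.eq}) at $x_{a+1}w_{a+1}+\cdots+x_{a+b}w_{a+b}$. Up to nonzero
factorials, the coefficients we get are distinct functions $c_{iI}$ on
$V^{a+b}$. By (\ref{restr.lem}), our polynomial does not vanish
identically on them. Fix suitable $w_{a+1},\dots,w_{a+b}$. Strength
cannot increase under a linear substitution. So we have a nonzero
polynomial function $\Delta_\rho$ on $V^a$ whose nonvanishing implies
that (\ref{der.eq}) has strength $>\rho$. By (\ref{ultra}) there is a
point of $V^a$ where no $\Delta_\rho$ vanishes, as required.

Now let $w=\sum\lambda_lw_l$ with $0\neq\lambda\in K^a$. The forms
$\partial_w^jg_i$ with $j<d_i$ are nontrivial combinations of disjoint
parts of the list (\ref{der.eq}), so $w$ is admissible. Let
$J=\{i: d_i\geq 2\}$. The linear map
$$
K^a\otimes K^J\to Q,\qquad \lambda\otimes e_i\mapsto\partial_wg_i,
$$
is injective. The preimage of $S$ thus lies in $T\otimes K^J$ for a
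subspace $T\subset K^a$ of dimension $\leq m\dim S$. If
$a>m\dim S+\operatorname{codim}V_0$, we can take $\lambda\notin T$ with
$w\in V_0$.\qed

\begin{lem}\label{int.lem}
Let $P_1,\dots,P_c$ be a strong system over a field $F\supset K$.
\begin{enumerate}
\item Suppose that the $P_i$ lie in $F[g_1,\dots,g_m]$, where $g$ is a
strong system of forms in $R$. Then the $g_j$ are algebraically
independent, and the $P_i$ are part of a system of $m$ generators of
this polynomial ring.
\item There is a finite dimensional $W_0\subset V$ such that, for every
finite dimensional $W\supset W_0$, the scheme $(P=0)\subset W_F$ is
geometrically integral of codimension $c$. In particular, it contains a
smooth solution over a finite separable extension of $F$.
\end{enumerate}
\end{lem}

Proof. Algebraic independence is the case $a=1$ of (\ref{restr.lem}).
The images in $Q_F$ of the leading forms of the $P_i$ are independent
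combinations of the images of the $g_j$. Complete them, using $m-c$ of
the $g_j$, to a basis of the span of all these images. By induction on
the degree, the $P_i$ and the chosen $g_j$ generate
$F[g_1,\dots,g_m]$. This proves (1).

For (2), choose $g$ as in (1), which is possible by (\ref{ultra}).
In $m+2$ variables, $m$ general forms cut out a smooth curve in
$\p^{m+1}$. So by (\ref{restr.lem}) there is a $W_0$ of dimension $m+2$
on which the $g_j$ have this property. Let $W\supset W_0$, and work
over an algebraically closed field containing $K$. Let
$C=(g=0)\subset W$, and let $\Sigma\subset C$ be the cone where $dg$
has rank $<m$. Since $\Sigma$ has no nonzero point in $W_0$, its
codimension in $W$ is at least $m+2$. Therefore $C$ is a complete
intersection which is regular in codimension 1. It is normal and
connected, hence integral.

As the $g_j$ form a regular sequence on $W$, the coordinate ring of any
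fiber of $g:W\to\A^m$, filtered by degree, has the coordinate ring of
$C$ as its associated graded ring. So all fibers are geometrically
integral of codimension $m$, and $g$ is flat. By (1), $(P=0)\subset W_F$
is the preimage of an affine space of codimension $c$ in $\A^m_F$.
It is thus geometrically integral of codimension $c$. Its smooth locus
is then nonempty and has a point over a finite separable extension.\qed

\begin{lem}\label{curve.lem}
Let $g_1,\dots,g_m\in R$ be a strong system of forms of degrees $d_i$,
let $v$ be admissible and let $E\geq1$. For $1\leq l\leq d_iE$ let
$G_{il}$ be the coefficient of $s^l$ in
$$
g_i(v+\eta_1s+\cdots+\eta_Es^E).
$$
Then the $G_{il}$ make up a strong system on $V^E$. The same holds
after subtracting constants from any field $F\supset K$.
\end{lem}

Proof. Give $\eta_a$ the weight $a$, so that $G_{il}$ has weight $l$.
For $l\leq d_i$ its leading form is
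$$
\frac{1}{(d_i-l)!}\,(\partial_v^{\,d_i-l}g_i)(\eta_1),
$$
of degree $l$. For $l>d_i$ its part of degree $d_i$ is the coefficient
of $s^l$ in $g_i(\eta_1s+\cdots+\eta_Es^E)$. We must show that these
forms are independent modulo sums of products. It suffices to consider
a relation among those of one weight $l$ and one degree $j$.

If $j=l$, set $\eta_2=\cdots=\eta_E=0$. The relation is then trivial
since $v$ is admissible. If $j<l$, only indices with $d_i=j$ occur, and
$l\leq jE$. Substitute $\eta_a=\lambda_ay$ with $\lambda_a\in K$ and
$y\in V$. Each form in the relation becomes $g_i(y)$ times the
coefficient of $s^l$ in $(\lambda_1s+\cdots+\lambda_Es^E)^j$. Since
$j!\neq 0$ in $K$, this coefficient is nonzero for suitable
$\lambda_a$. The relation is again trivial, because $g$ is strong.\qed

\end{document}
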